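# On the cocenter of the Hecke algebra of a Coxeter group

Claude

*Autonomous unpublished manuscript*

## 0. Introduction and statement of the theorems

**0.1.** Let $W$ be a Coxeter group with a finite set $S$ of simple reflections and length function $l$. We do not assume that $W$ is finite, affine or crystallographic. Let $\delta$ be an automorphism of $W$ with $\delta(S)=S$. We set $\tilde W=W\rtimes\langle\delta\rangle$, $D=W\delta$ and $l(u\delta^i)=l(u)$ for $u\in W$.

For $J\subset S$ let $W_J$ be the subgroup generated by $J$. Its orbits on $D$ under conjugation are called *$J$-classes*. For a $J$-class $\mathcal O$ let $l(\mathcal O)$ be the smallest length of an element of $\mathcal O$; the elements of this length are called *$J$-minimal*. We write $g\approx_Jg'$ if $g'$ is obtained from $g$ by successive conjugations by elements of $J$, none of which changes the length. When $J=S$ we say simply "class" and "minimal".

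Let $\mathcal A^+=\mathbb Z[a_s,b_s;\,s\in S]$, where $a_s=a_t$ and $b_s=b_t$ whenever $s,t$ are conjugate in $\tilde W$. We fix a commutative $\mathcal A^+$-algebra $k$ satisfying one of the following conditions.

(1) Every $b_s$ is invertible in $k$.

(2) Every $b_s$ is zero in $k$.

Consider the $k$-algebra with basis $T_g$ ($g\in\tilde W$) in which $T_gT_{g'}=T_{gg'}$ if $l(gg')=l(g)+l(g')$, and $T_s^2=a_sT_s+b_s$ for $s\in S$. Let $H$, $H_J$, $M$ be the spans of the $T_g$ with $g$ in $W$, $W_J$, $D$ respectively. Thus $H$ is the Hecke algebra of $W$ and $M$ is an $H$-bimodule. We set
$$M_J=M/[H_J,M].$$
Then $M_S$ is the $\delta$-twisted *cocenter* of $H$, and the other $M_J$ are the *partial cocenters*. The following relations hold in $M_J$:

(a) $T_g=T_{g'}$ if $g\approx_Jg'$;

(b) $T_g=a_sT_{gs}+b_sT_{sgs}$ if $s\in J$ and $l(sgs)<l(g)$.

**Theorem 0.2.** *Let $J\subset S$.*

*(a) If $g\in D$ is not $J$-minimal, there exist $g'\approx_Jg$ and $s\in J$ such that $l(sg's)<l(g')$.*

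*(b) In case (1), the elements $T_g$, for $g$ a $J$-minimal element of a given $J$-class $\mathcal O$, all have the same image $T_{\mathcal O}$ in $M_J$. The $T_{\mathcal O}$ form a $k$-basis of $M_J$.*

*(c) In case (2), $M_J$ has a $k$-basis consisting of the images of the $T_g$, where $g$ runs through representatives for the $\approx_J$-classes of $J$-minimal elements.*

In particular, *class polynomials* exist for every Coxeter group. Repeated use of 0.1(a),(b) gives $T_g=\sum_{\mathcal O}f_{g,\mathcal O}T_{\mathcal O}$ with $f_{g,\mathcal O}\in\mathbb N[a_s,b_s]$, and the result does not depend on the choices made.

**0.3.** We describe what was known, taking $J=S$.

For finite $W$, parts (a),(b) are due to Geck and Pfeiffer [GP1], [GP2] when $\delta=1$, and to Geck, Kim and Pfeiffer [GKP] and He [H1] in general. A uniform proof was found by He and Nie [HN1]. Part (c) is due to He [H2]. For affine Weyl groups see [HN2], [HN3].

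For arbitrary $W$ and $\delta=1$, Marquis [M] proved (a) and the first assertion of (b). This gives a spanning set and leaves the question of linear independence. He and Schremmer [HS] recently answered it for the Weyl groups of Kac–Moody groups with $\delta=1$. They point out that linear independence remains open in the twisted case. They also raise the cases of partial cocenters, of general Coxeter systems, and of the $0$-Hecke algebra.

Theorem 0.2 covers these four cases, with unequal parameters. We do not treat parameters which satisfy neither (1) nor (2).

The cocenter is the Hochschild homology group $HH_0(H,M)$. Our method gives the higher groups as well.

**Theorem 0.4.** *Assume that we are in case (1), that $k$ is a field of characteristic $0$, and that $H_J$ is semisimple whenever $W_J$ is finite. Then for all $p\ge0$,*
$$HH_p(H,M)\cong\bigoplus_CH_p(Z_W(w_C),k),$$
*where $C$ runs through the classes in $D$ and $w_C\in C$.*

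The hypothesis holds for generic parameters, and for $k=\mathbb C$ with $a_s$ real and $b_s>0$. For $\delta=1$ the right-hand side is $HH_p(kW)$, by Burghelea [Bu]. Thus $H$ and $kW$ have the same Hochschild homology. For affine Hecke algebras with positive parameters this is a theorem of Solleveld [So].

**0.5.** Our starting point is an idea of Lusztig [L, §§1, 2]. For an elliptic class in a finite Weyl group, he joins the minimal elements into a graph by means of the cyclic shifts $pq\mapsto qp$. To these shifts he attaches maps $\sigma(p)$ of varieties, which factorize a map $\Psi$ of Frobenius type. He conjectured that the loops in the graph account for the whole centralizer; this was proved in [HN1].

We show that, in any Coxeter group, cyclic shifts account for the homotopy type of the centralizer. On the Davis complex, the analogue of $\Psi$ is $x\mapsto wx$, and the analogue of $\sigma(p)$ moves $x$ part of the way towards $wx$. Using these maps we prove that, for every $n$, the chambers at which $w$ has length at most $n$ form an empty or contractible subcomplex (Proposition 1.4). We then construct a complex whose $H_0$ is the cocenter, and contractibility shows that only the minimal elements contribute to its homology.

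Several ingredients come from earlier work. Displacement functions were introduced into this subject by He and Nie [HN1], [HN2], and the Davis complex by Marquis [M]. Li, Nadler and Yun [LNY] used sublevel sets of length, together with a gradient flow, to study the cocenter of the affine Hecke category. The recursion in 2.3 goes back to Bédard [Be] and He [H1]. For affine $W$, a resolution like that of §5 appears in [OS].

**0.6. Notation.** A subset $J\subset S$ is *spherical* if $W_J$ is finite; we then also call the cosets $cW_J$ spherical. For $w\in D$ and $c\in W$ we set $w_c=c^{-1}wc$. We set $\mathcal A=\mathcal A^+[b_s^{-1};\,s\in S]$. The formation of $M_J$ commutes with change of $k$.

## 1. Cyclic shifts on the Davis complex

**1.1.** Let $X$ be the Davis complex, that is, the geometric realization of the set of spherical cosets ordered by inclusion. The elements of $W$ are called *chambers*. For a chamber $c$ let $\bar c$ be the subcomplex spanned by the spherical cosets containing $c$. The group $\tilde W$ acts on chambers by $u\delta^i\cdot c=u\delta^i(c)$, and it acts properly and cocompactly on $X$. By Moussong's theorem, $X$ has a complete $\tilde W$-invariant CAT(0) metric $d$.

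The fixed point sets of the reflections of $W$ are the *walls*. They form a locally finite family. We use the following standard facts; see [D, Ch. 12], [AB, §12.3] and, for (b), [N,  §3].

(a) Each wall bounds two closed convex half-spaces, and each $\bar c$ lies in exactly one of them. The number of walls separating $c$ from $c'$ is $l(c^{-1}c')$.

(b) A geodesic which has two points in a wall is contained in that wall.

(c) For $x\in X$, the set $R_x=\{c;\,x\in\bar c\}$ is a spherical coset. For any chamber $c$ there is a unique $c^x\in R_x$ which is on the same side as $c$ of every wall through $x$.

Of every wall not through $x$, the chamber $c^x$ is on the same side as $x$.

**1.2.** We fix $w\in D$. Let $C$ be its class and $Z=Z_W(w)$. By 1.1(a), exactly $l(w_c)$ walls separate $c$ from $w\cdot c$.

We say that $c'$ lies *between* $c$ and $c''$ if no wall separates $c'$ from both. If $c'$ lies between $c$ and $w\cdot c$, then $w_c=pq$ and $w_{c'}=qp$, where $p=c^{-1}c'$ and $l(w_c)=l(p)+l(q)$. Hence

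(a) *if $c'$ lies between $c$ and $w\cdot c$, then $l(w_{c'})\le l(w_c)$.*

For $s\in S$, we call the step $c\to cs$ a *shift* if $l(sw_c)<l(w_c)$ or $l(w_cs)<l(w_c)$. Equivalently, $cs$ lies between $c$ and one of $w^{\pm1}\cdot c$. A shift is *level* if $l(w_{cs})=l(w_c)$. The reverse of a level shift is a level shift. By the exchange condition,

(b) *if $l(w_{cs})\le l(w_c)$, then either $c\to cs$ is a shift or $w_{cs}=w_c$.*

Let $E$ be the set of points where the function $f(x)=d(x,wx)$ attains its minimum. It is nonempty, closed, convex, and stable under $Z$ and $w$. Either $w$ fixes $E$ pointwise, or $E$ is the union of the *axes* of $w$, that is, of the geodesic lines which $w$ translates. See [BH, II.6]. Let $\pi:X\to E$ be the nearest point projection.

**1.3.** A set $Y$ of chambers is *convex* if it is the set of all chambers in some intersection of half-spaces; we allow $Y=W$. Let $|Y|$ be the intersection of all closed half-spaces containing $Y$. By 1.1(c),

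(a) *if $c\in Y$ and $x\in|Y|$, then $c^x\in Y$.*

Assume that $Y$ is nonempty, convex and $w$-stable. Then any shift starting in $Y$ ends in $Y$. Let $Z_Y$ be the stabilizer of $Y$ in $Z$. We set
$$m=\min_{c\in Y}l(w_c),\qquad Y_n=\bigcup_{c\in Y,\ l(w_c)\le n}\bar c,\qquad E_Y=E\cap|Y|.$$
When $Y=W$ we write $X_n$ instead of $Y_n$; in this case $m=l(C)$.

A simplex lies in $Y_n$ if and only if its smallest vertex does, so $Y_n$ is a full subcomplex of $X$. Since $C$ has finitely many elements of length at most $n$, there are finitely many $Z$-orbits of chambers $c$ with $l(w_c)\le n$. Hence $Z\backslash X_n$ is compact.

The nearest point projection $\pi'$ onto $|Y|$ commutes with $w$ and does not increase distances, so $\pi'(E)\subset E$. For $x\in|Y|$ we have $d(x,\pi'\pi x)\le d(x,\pi x)$, hence $\pi'\pi x=\pi x$. Thus

(b) $\pi(|Y|)\subset E_Y$; *in particular $E_Y$ is nonempty and convex.*

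**Proposition 1.4.** *For $n\ge m$ we have $E_Y\subset Y_n$, and this inclusion is a $Z_Y$-equivariant homotopy equivalence. In particular $Y_n$ is contractible.*

The proof occupies 1.5–1.7.

**1.5.** We show that $E_Y\subset Y_m$. Let $y\in E_Y$.

If $wy\ne y$, then $y$ lies on an axis $A$, and $A\subset|Y|$. By 1.1(b), the points of $A$ lying on a wall which does not contain $A$ form a discrete set. Since $Y_m$ is closed, we may assume that $y$ is not one of these points. Thus, whether or not $wy=y$, the set $\mathcal W$ of walls through $y$ is $w$-stable.

Choose $c\in Y$ with $l(w_c)=m$ and let $c'=c^y\in Y$. It is enough to show that $l(w_{c'})\le l(w_c)$. Let $\mu$ be a wall separating $c'$ from $w\cdot c'$.

Suppose that $\mu\in\mathcal W$. Then $c'$ is on the same side of $\mu$ as $c$. Since $w^{-1}\mu\in\mathcal W$, the chamber $w\cdot c'$ is on the same side of $\mu$ as $w\cdot c$. So $\mu$ separates $c$ from $w\cdot c$.

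Suppose that $\mu\notin\mathcal W$. Then $y$ and $wy$ lie strictly on opposite sides of $\mu$. Hence $wy\neq y$, and $\mu$ meets $A$ in a single point, which lies between $y$ and $wy$. The distance to $\mu$ is a convex function on $A$ vanishing only at that point, so it tends to infinity in both directions. The distance from $w^jy$ to the points of $w^j\bar c$ is bounded independently of $j$. Therefore $\mu$ separates $w^{-j}\cdot c$ from $w^j\cdot c$ for large $j$, and some translate $w^i\mu$ separates $c$ from $w\cdot c$. This translate is not in $\mathcal W$. It determines $\mu$, which is the only wall in its $\langle w\rangle$-orbit meeting $[y,wy]$.

We have obtained an injection from the walls separating $c'$ and $w\cdot c'$ into the walls separating $c$ and $w\cdot c$. This proves the claim.

**1.6.** For $t\in[0,1]$ let $\sigma_t(x)$ be the point of $[x,wx]$ at distance $tf(x)$ from $x$. It depends continuously on $(t,x)$. The maps $\sigma_t$ commute with $Z$ and preserve $E$ and $|Y|$. They do not increase the distance to $E$, since that distance is convex and $w$-invariant. We show:

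(a) *if $x\in\bar c$ and $y=\sigma_t(x)$, then $c^y$ lies between $c$ and $w\cdot c$.*

A wall through $y$ does not separate $c^y$ from $c$. Consider a wall not through $y$ which has $c$ and $w\cdot c$ on the same side. The corresponding closed half-space contains $x$ and $wx$, hence $y$, hence $c^y$. This proves (a).

From (a), 1.2(a) and 1.3(a) we see that $\sigma_t(Y_n)\subset Y_n$. We set $\sigma=\sigma_{1/2}$ and show:

(b) *for any $n$ and any $\epsilon>0$ there exists $N$ such that $d(\sigma^Nx,E)<\epsilon$ for all $x\in X_n$.*

We have
$$f(\sigma x)\le d(\sigma x,wx)+d(wx,w\sigma x)=f(x).$$
If equality holds and $wx\ne x$, then $\bigcup_jw^j[x,wx]$ is a local geodesic, hence an axis. Thus $f(\sigma x)<f(x)$ for all $x\notin E$.

Since $Z\backslash X_n$ is compact, $f$ is bounded on $X_n$, and there exists $\eta>0$ such that $f(\sigma x)\le f(x)-\eta$ for all $x\in X_n$ with $d(x,E)\ge\epsilon$. Any $N>\eta^{-1}\sup_{X_n}f$ has the property required in (b).

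**1.7.** Let $U$ be the set of points of $X$ having a nonzero barycentric coordinate at some vertex of $Y_n$. Discarding the coordinates at the other vertices and rescaling defines a $Z_Y$-equivariant retraction $r:U\to Y_n$. By cocompactness there exists $\epsilon>0$ such that any two disjoint closed simplices of $X$ are at distance at least $\epsilon$. Then $U$ contains the open $\epsilon$-neighbourhood of $Y_n$. Choose $N$ as in 1.6(b).

The maps $\sigma_t$ give a homotopy in $Y_n$ from the identity to $\sigma^N$. For $x\in Y_n$, the point $\pi\sigma^Nx$ lies in $E_Y\subset Y_n$, by 1.3(b) and 1.5. The geodesic from $\sigma^Nx$ to this point has length less than $\epsilon$, so it lies in $U$. Applying $r$ to it, we get a homotopy in $Y_n$ from $\sigma^N$ to $\pi\sigma^N$.

Both homotopies are $Z_Y$-equivariant and keep $E_Y$ inside $E_Y$. Hence $\pi\sigma^N:Y_n\to E_Y$ is an equivariant homotopy inverse of the inclusion. Proposition 1.4 is proved.

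## 2. Finite groups and partial conjugation

**2.1.** In 2.1 and 2.2 we assume that $W$ is finite. We use two published results.

(a) *Theorem 0.2(a) holds for $J=S$. Any two minimal elements of a class are linked by a chain of minimal elements in which consecutive terms $g,g'$, in some order, satisfy $pg=g'p$ and $l(pg)=l(p)+l(g)$ for some $p\in W$.*

See [GP1], [GKP], [H1], [HN1]. The *support* of $g=u\delta$ is the smallest $\delta$-stable $K\subset S$ such that $u\in W_K$.

(b) *Let $w$ be minimal with support $S$. Any chamber $c$ with $l(w_c)=l(w)$ is joined to the chamber $1$ by level shifts.*

Indeed, such a $w$ is elliptic, by [GP2, §3.1] and [H1, §7]. The assertion is then the conjunction of [L, 1.1(b)] and the conjecture [L, 1.2(a)]. Both are proved for all finite Coxeter groups in [HN1].

**2.2.** We recall why Theorem 0.2(b),(c) hold for finite $W$ and $J=S$. The proposed bases span $M_S$, by 2.1(a) and 0.1(a),(b).

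In case (1) we may take $k=\mathcal A$. In the notation of 2.1(a) we have $T_pT_g=T_{g'}T_p$, so $T_g$ and $T_{g'}$ have the same image. Let $k_0$ be the localization of $\mathbb Q\otimes\mathcal A$ at the maximal ideal generated by the $a_s$ and the $b_s-1$. Over $k_0$ the algebra $H$ is separable, since its reduction $\mathbb QW$ is. Hence $M_S$ is a direct summand of $M$, so it is free. Reduction modulo the maximal ideal shows that its rank is the number of classes. Our spanning set is therefore independent over $k_0$, hence over $\mathcal A$.

Now consider case (2). The products $T_sT_g$ and $T_gT_s$ are multiples of basis elements with the same support. Hence any linear relation in $M_S$ splits according to supports, and the part with support $K$ is a relation in the cocenter for $(W_K,\delta)$. By 2.1(b), minimal elements with support $K$ which are not $\approx_S$-equivalent lie in different $K$-classes. The class polynomials of $(W_K,\delta)$ lie in $\mathcal A^+$, so they specialize to linear forms on this cocenter. These forms show that the relation is trivial.

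**2.3.** Now let $W$ and $J$ be arbitrary. Let $v\in D$ be the shortest element of a double coset $W_JvW_J$, and let $K=J\cap vJv^{-1}$. It is standard (see [AB, §2.3]) that
$$W_J\cap vW_Jv^{-1}=W_K.$$
Moreover, each $g\in W_JvW_J$ is uniquely $g=pvq$, where $p,q\in W_J$ and $p$ is shortest in $pW_K$; and then $l(g)=l(p)+l(v)+l(q)$. We draw three consequences.

(a) *Each $J$-class $\mathcal O\subset W_JvW_J$ meets $vW_J$ in a single $K$-class. More precisely, if $u\in W_J$ and both $g$ and $u^{-1}gu$ lie in $vW_J$, then $u\in W_K$.*

Indeed, $pvq$ is conjugate to $vqp$; and the hypothesis on $u$ gives $u^{-1}v\in vW_J$.

(b) *Any $g\in W_JvW_J$ either satisfies the conclusion of 0.2(a), or is $\approx_J$-equivalent to an element of $vW_J$. Hence $l(\mathcal O)=l(\mathcal O\cap vW_J)$.*

To see this, conjugate $pvq$ successively by the letters of a reduced expression of $p$. As long as the length has not dropped, the next step is a shift. If the length never drops, we reach $vqp$ by level shifts.

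Let $M^v$ be the span of the $T_g$ with $g\in W_JvW_J$, and let $N^v=T_vH_J$. As an $H_J$-bimodule, $M$ is the direct sum of the $M^v$. As an $H_K$-bimodule, $N^v$ is a direct summand of $M$, since $vW_J$ is a union of double cosets of $W_K$. Multiplication identifies $H_J\otimes_{H_K}N^v$ with $M^v$. Therefore

(c) *inclusion induces an isomorphism $N^v/[H_K,N^v]\to M^v/[H_J,M^v]$.*

Its inverse sends $h\otimes x$ to $xh$.

**Lemma 2.4.** *Let $J\subset S$. Assume that the case "$J=S$" of Theorem 0.2 holds for every $W_L$ with $L\subset J$, and for every automorphism of $W_L$ preserving $L$. Then Theorem 0.2 holds for $(W,\delta,J)$.*

We argue by induction on $|J|$, treating each double coset $W_JvW_J$ separately.

If $K=J$, then $v$ normalizes $J$ and $l(uv)=l(u)+l(v)$ for $u\in W_J$. The assertions are then those of the hypothesis for $W_J$ with the automorphism $u\mapsto vuv^{-1}$.

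If $K\ne J$, the theorem holds for $(W,\delta,K)$ by induction. Parts (a) and (b) for $J$ follow at once from 2.3(a)–(c). In case (2), we obtain from 2.3(c) a basis indexed by the $\approx_K$-classes of $K$-minimal elements in $vW_J$. By 2.3(b) these elements are $J$-minimal, and every $\approx_J$-class of $J$-minimal elements of the double coset contains one of them. Two which are not $\approx_K$-equivalent have different images in $M_J$ (we may take $k\ne0$), so they are not $\approx_J$-equivalent. This gives (c), and the lemma is proved.

By 2.2 and the lemma, *Theorem 0.2 holds whenever $J$ is spherical*. By the lemma again, it remains only to prove it for $J=S$.

## 3. Proof of Theorem 0.2(a),(b)

**3.1.** We prove (a). Let $w\in C$ have length $n>l(C)$. It is enough to find a gallery from the chamber $1$ along which $l(w_c)$ never exceeds $n$ and eventually becomes smaller than $n$.

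Choose $x_0\in\bar1$ and let $c_0=1$. Define $x_{i+1}=\sigma(x_i)$ and $c_{i+1}=c_i^{x_{i+1}}$. By 1.6(a), every chamber on a minimal gallery from $c_i$ to $c_{i+1}$ lies between $c_i$ and $w\cdot c_i$. By 1.2(a), we have $l(w_c)\le n$ along all these galleries.

By 1.6(b), $d(x_i,E)$ tends to $0$. The chambers $c_i$ lie in finitely many $Z$-orbits, so some $\bar c_i$ contains a point $y\in E$. By 1.5, the spherical coset $R_y$ contains a chamber $c$ with $l(w_c)=l(C)$. If $l(w_{c_i})$ is still $n$, we continue the gallery inside $R_y$, using Theorem 0.2(a) for spherical subsets. This proves (a).

**3.2.** We now treat cases (1) and (2) together. In case (1), write $g\sim_Jg'$ if $g,g'$ have the same length and lie in the same $J$-class. In case (2), let $\sim_J$ be $\approx_J$. Let $I_J$ be the set of $\sim_J$-classes of $J$-minimal elements.

For spherical $J$, we know that $M_J$ has a basis $T_\Sigma$ ($\Sigma\in I_J$). Let $J\subset J'$ be spherical. By 0.2(a) and 0.1(a),(b), the natural map $M_J\to M_{J'}$ has the following form.

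(a) *If the elements of $\Sigma$ are $J'$-minimal, then $T_\Sigma$ is sent to $T_{\Sigma'}$, where $\Sigma\subset\Sigma'\in I_{J'}$. Otherwise it is sent to a combination of basis elements of strictly smaller length.*

We define a chain complex $\mathcal C$ by
$$\mathcal C_p=\bigoplus_{J_0\subsetneq\dots\subsetneq J_p}M_{J_0},\qquad\partial=\sum_{i=0}^p(-1)^i\partial_i.$$
The sum is over chains $\mathbf J$ of spherical subsets, the empty set included. The map $\partial_i$ omits $J_i$, and $\partial_0$ also applies the natural map $M_{J_0}\to M_{J_1}$. Since $H$ is generated by the $T_s$, we have

(b) $H_0(\mathcal C)=M\big/\sum_{s\in S}[T_s,M]=M_S$.

The complex $\mathcal C$ has a basis consisting of the pairs $(\mathbf J,\Sigma)$ with $\Sigma\in I_{J_0}$.

Let $\Xi$ be any $\sim_S$-class in $D$; its elements need not be minimal. Let $\mathcal C^\Xi$ be the complex with basis the $(\mathbf J,\Sigma)$ such that $\Sigma\subset\Xi$. Its differential is that of $\mathcal C$, except that $\partial_0(\mathbf J,\Sigma)$ is replaced by $0$ when the elements of $\Sigma$ are not $J_1$-minimal.

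**Proposition 3.3.** *(a) If the elements of $\Xi$ are not minimal, then $\mathcal C^\Xi$ is acyclic.*

*(b) If they are minimal, then $H_0(\mathcal C^\Xi)$ is free of rank one. The elements $(\emptyset,\{g\})$, $g\in\Xi$, all represent the same generator.*

We first deduce Theorem 0.2(b),(c) for $J=S$. A minimal element is $J$-minimal for every $J$. Hence, by 3.2(a), the sum
$$\mathcal C'=\bigoplus_{\Xi\text{ minimal}}\mathcal C^\Xi$$
is a *subcomplex* of $\mathcal C$. Filter $\mathcal C/\mathcal C'$ by length. This filtration is exhaustive and bounded below. By 3.2(a), the associated graded complex is the direct sum of the remaining $\mathcal C^\Xi$, which are acyclic. Therefore

(c) $H_*(\mathcal C)=\bigoplus_{\Xi\text{ minimal}}H_*(\mathcal C^\Xi)$.

In degree zero this is the required statement, by 3.2(b) and part (b) of the proposition.

**3.4.** We prove Proposition 3.3 in case (1). Here $\Xi$ consists of the elements of some length $n$ in a class $C$. Fix $w\in C$ and use the notation of §1.

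A $p$-simplex of $X$ is given by a chain $\mathbf J$ and a coset $cW_{J_0}$. Sending $cW_{J_0}$ to the $J_0$-class $\mathcal O$ of $w_c$ gives a bijection from $Z\backslash W/W_{J_0}$ to the set of $J_0$-classes in $C$. The simplex lies in $X_n$ if and only if $l(\mathcal O)\le n$. The group $Z$ preserves the types of vertices, so the $Z$-orbits of simplices are the cells of a CW structure on $Z\backslash X$. It follows that

(a) *$\mathcal C^\Xi$ is the cellular chain complex of the pair $(Z\backslash X_n,\,Z\backslash X_{n-1})$ with coefficients in $k$.*

If $n>l(C)$, then $X_{n-1}\subset X_n$ is a $Z$-equivariant homotopy equivalence, by Proposition 1.4. So $\mathcal C^\Xi$ is acyclic. If $n=l(C)$, then $X_{n-1}$ is empty and $X_n$ is connected, which gives 3.3(b).

This completes the proof of Theorem 0.2(b).

## 4. Proof of Theorem 0.2(c)

**4.1.** It remains to prove Proposition 3.3 in case (2). Part (b) is immediate: the basis elements of $\mathcal C^\Xi_0$ are the vertices of a graph whose edges are the basis elements of $\mathcal C_1^\Xi$, and this graph is connected by the definition of $\approx_S$.

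For part (a) we apply Proposition 1.4 to a smaller convex set. Fix $w\in D$. For a chamber $c$, let $Y(c)$ be the smallest convex set containing all the $w^j\cdot c$. It is $w$-stable. If $c\to c'$ is a shift, then $c'\in Y(c)$, so $Y(c')\subset Y(c)$. Hence level shifts do not change $Y(c)$.

**Lemma 4.2.** *Let $J$ be spherical and let $w_c$ be $J$-minimal. Any $c'\in cW_J\cap Y(c)$ with $l(w_{c'})=l(w_c)$ is joined to $c$ by level shifts inside $cW_J$.*

We argue by induction on $|J|$. Let $v,K$ be attached to $W_Jw_cW_J$ as in 2.3. By the proof of 2.3(b), we can apply level shifts inside $cW_J$ to $c$ and $c'$ so that $w_c,w_{c'}\in vW_J$. This does not change $Y(c)$, and $c'$ remains in $Y(c)$. Then $c'\in cW_K$ by 2.3(a). If $K\ne J$, the induction hypothesis applies.

Assume that $K=J$. Replacing $w$ by $w_c$, we may assume that $c=1$ and $w=uv$ with $u\in W_J$. Let $L$ be the smallest subset of $J$ which is normalized by $v$ and satisfies $u\in W_L$. For every $j\in\mathbb Z$ we have $w^j=u_jv^j$ with $u_j\in W_L$.

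The element $v^j$ permutes the simple roots of $J$, so no wall of $W_J$ separates $1$ from $v^j\cdot1$. Hence a wall of $W_J$ which separates $1$ from $w^j\cdot1$ also separates $1$ from $u_j$, and is a wall of $W_L$. Since $c'\in W_J\cap Y(1)$, it follows that only walls of $W_L$ separate $1$ from $c'$. Thus $c'\in W_L$.

We now apply 2.1(b) to $W_L$ with the automorphism induced by $v$. The lemma follows.

**4.3.** Let $w\in\Xi$, where $\Xi$ is a $\approx_S$-class of elements of length $n$ which are not minimal. Let $Y=Y(1)$, and let $\Gamma$ be the set of chambers joined to $1$ by level shifts. Then $Y(c)=Y$ for all $c\in\Gamma$. Hence the stabilizer $Z'$ of $\Gamma$ in $Z$ is contained in $Z_Y$. By 1.2(b), the map $c\mapsto w_c$ sends $\Gamma$ onto $\Xi$.

By 0.2(a) and 1.2(b), some sequence of shifts starting at $1$ lowers the length. These shifts stay in $Y$, so $m\le n-1$. By Proposition 1.4, the cellular chain complex $\mathcal D$ of the pair
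$$(Z'\backslash Y_n,\ Z'\backslash Y_{n-1})$$
is acyclic. We show that $\mathcal C^\Xi$ is a direct summand of $\mathcal D$.

Call a spherical coset $R$ *live* if it meets $Y$ and the minimum of $l(w_c)$ on $R\cap Y$ is $n$. The complex $\mathcal D$ has as a basis the $Z'$-orbits of simplices whose smallest vertex is live.

Let $c\in\Gamma$ and $R=cW_J$. If $w_c$ is $J$-minimal, then $R$ is live. If it is not, then shifts inside $R$ lower the length without leaving $Y$, so $R$ is not live. Combining this with Lemma 4.2, we obtain:

(a) *if $R$ is live and meets $\Gamma$, then the chambers $c\in R\cap Y$ with $l(w_c)=n$ all lie in $\Gamma$, and they are joined to one another by level shifts inside $R$.*

By (a), if $R\subset R'$ are both live, then $R$ meets $\Gamma$ if and only if $R'$ does. Hence the simplices whose smallest vertex is live and meets $\Gamma$ span a direct summand $\mathcal D'$ of $\mathcal D$.

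To a live coset $cW_J$ with $c\in\Gamma$ we attach the $\approx_J$-class of $w_c$. By (a), this gives a well-defined map onto $\{\Sigma\in I_J;\,\Sigma\subset\Xi\}$. It is constant on $Z'$-orbits.

Suppose that $cW_J$ and $c'W_J$ have the same image, where $c,c'\in\Gamma$. After moving $c$ by level shifts inside $cW_J$, we have $w_c=w_{c'}$. Then $z=c'c^{-1}$ lies in $Z$. The set $z\Gamma$ consists of the chambers joined to $c'$ by level shifts, so $z\Gamma=\Gamma$ and $z\in Z'$. Thus the fibres of our map are exactly the $Z'$-orbits.

We have identified the bases of $\mathcal D'$ and $\mathcal C^\Xi$. The differentials agree, by the criterion for liveness given above. Hence $\mathcal C^\Xi$ is acyclic. This completes the proof of Proposition 3.3 and of Theorem 0.2.

## 5. Proof of Theorem 0.4

**5.1.** Assume that we are in case (1). Define a complex of $H$-bimodules
$$P_p=\bigoplus_{J_0\subsetneq\dots\subsetneq J_p}H\otimes_{H_{J_0}}H,$$
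with the differential of 3.2 and with the augmentation $P_0\to H$ given by multiplication. We show:

(a) *$P_\bullet\to H$ is a resolution.*

For a spherical coset $R=cW_J$ with shortest element $c$, put
$$e_R=T_c\otimes T_c^{-1}\in H\otimes_{H_J}H.$$
For fixed $J$, these elements form a basis of $H\otimes_{H_J}H$ as a right $H$-module.

Let $J\subset J'$ and $R'=cW_{J'}$. Write $c=c'u$, where $c'$ is shortest in $R'$ and $u\in W_{J'}$. Then $T_c=T_{c'}T_u$, so $e_R$ is sent to $e_{R'}$. The augmentation sends $e_R$ to $1$. Hence $P_\bullet\to H$ is the augmented simplicial chain complex of $X$ with coefficients in $H$. Since $X$ is contractible, (a) follows.

**5.2.** Now assume the hypotheses of Theorem 0.4. For spherical $J$ the algebra $H_J$ is separable over $k$, so $H\otimes_{H_J}H$ is a projective $H$-bimodule. Tensoring this bimodule with $M$ over $H\otimes H^{\mathrm{op}}$ gives $M_J$. By 5.1(a) we therefore have $HH_*(H,M)=H_*(\mathcal C)$. From 3.3(c) and 3.4(a) we get
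$$HH_p(H,M)\cong\bigoplus_CH_p\big(Z_W(w_C)\backslash X_{l(C)};\,k\big),$$
where $X_{l(C)}$ is defined in terms of $w_C$.

By Proposition 1.4, $X_{l(C)}$ is contractible, and $Z_W(w_C)$ acts on it with finite stabilizers. Since $k$ has characteristic $0$, the homology of the quotient is $H_*(Z_W(w_C),k)$. Theorem 0.4 is proved.
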